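\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\Kb{\overline K}
\def\Qp{\overline{\mathbb Q}_p}
\def\Kab{K^{\rm ab}}
\def\h{\widehat h}
\def\mult{{\rm mult}}
\def\ord{{\rm ord}}
\def\Gal{{\rm Gal}}
\def\crit{{\rm crit}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{On the number of preperiodic points of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field, and $A\in K(z)$ a rational function of degree $n\geq 2$. We show that $A$ has $O(D^{\kappa})$ preperiodic points of degree at most $D$ over $K$, where $\kappa=250\log n$. If $A$ is neither a Latt\`es map nor conjugate to $z^{\pm n}$ or $\pm T_n$, we prove the same bound for the number of points of canonical height at most $cD^{-\kappa}$ and of degree at most $D$ over the maximal abelian extension of $K$. For such $A$, we deduce a power saving bound for the number of irreducible factors of $A^{\circ k}(z)-z$ and of $A^{\circ k}(z)-\alpha$, and we show that almost all periodic points of period dividing $k$ have degree exponential in $k$.
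\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be a number field, and $A\in K(z)$ a rational function of degree $n\geq 2$. We denote by $\h$ the canonical height on $\P^1(\Kb)$ attached to $A$. Thus $\h(A(x))=n\h(x)$, and $\h(x)=0$ exactly when $x$ is preperiodic. By the Northcott theorem, for every $D\geq 1$ the number $N_A(D)$ of preperiodic points $x$ with $[K(x):K]\leq D$ is finite. This paper deals with the problem of whether $N_A(D)$ is bounded by a power of $D$, that is, whether preperiodic points have large Galois orbits in the way torsion points do.

We call $A$ {\it special} if it is a Latt\`es map or is conjugate over $\Kb$ to $z^{\pm n}$ or $\pm T_n$, where $T_n$ is the Chebyshev polynomial. For special $A$, preperiodic points come from torsion points of an algebraic group, and a polynomial bound is classical. For other $A$ there is no group to use. Northcott's argument gives only $N_A(D)\leq \exp(O(D^2))$, and we know of no subexponential bound in the literature that is valid for all $A$. Baker \cite{bak} proved that a {\it single} extension of $K$ of degree $D\geq 2$ contains $O(D\log D)$ points of height at most $c/D$. However, this gives no control on the number of extensions in which such points occur. Habegger and Schmidt \cite{hs} obtained lower bounds for degrees of preperiodic points of certain postcritically finite polynomials. For $z^2-1$ their bound is exponential in the preperiod, but only linear in the period.

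Our main result solves the problem for every $A$. Throughout the paper,
$$\kappa=250\log n .$$

\begin{theorem}\label{t1}
For every rational function $A\in K(z)$ of degree $n\geq 2$ there exists a constant $C=C(A,K)$ such that $N_A(D)\leq CD^{\kappa}$ for all $D\geq 1$.
\end{theorem}

Notice that $N_A(D)\gg D$ for large $D$, as one sees from the solutions of $A^{\circ k}(z)=z$. Thus a polynomial bound is the right kind of bound, although we have made no attempt to optimize $\kappa$.

For non-special $A$ we prove more. Preperiodic points can be replaced by points of small height, and $K$ can be replaced by its maximal abelian extension $\Kab$.

\begin{theorem}\label{t2}
Let $A\in K(z)$ be a non-special rational function of degree $n\geq 2$. Then there exists a constant $C=C(A,K)$ such that for every $D\geq 1$ the conditions
$$[\Kab(x):\Kab]\leq D,\qquad \h(x)\leq \frac{1}{CD^{\kappa}}$$
are satisfied by at most $CD^{\kappa}$ points $x\in\P^1(\Kb)$.
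\end{theorem}

The example of $z^n$ shows that special functions must be excluded here. For $D=1$, Theorem \ref{t2} gives the Bogomolov property of $\Kab$ with respect to $\h$, and we claim no novelty in this case. That property was recently proved by Ferraguti and Pagano \cite{fp}, in connection with the conjecture of Andrews and Petsche \cite{ap}, which was also established by Ji, Song and Xie \cite{jsx}. The point of Theorem \ref{t2} is the polynomial dependence on $D$.

Theorem \ref{t2} can be read as a Lehmer type inequality with polynomially many exceptions. It does not give such an inequality for every non-preperiodic point, and we do not prove the dynamical Lehmer conjecture. For results on that conjecture for particular classes of polynomials, see \cite{hs}, \cite{hs2}, \cite{mel}.

Finally, we apply Theorem \ref{t2} to the factorization of iterates. Recall that a point is {\it exceptional} for $A$ if its backward orbit is finite.

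\begin{theorem}\label{t3}
Let $A\in K(z)$ be a non-special rational function of degree $n\geq 2$, let $\alpha\in\P^1(K)$ be a non-exceptional point, and set $\delta=1/(\kappa+1)$. Let $X_k\subset\P^1(\Kb)$ be the set of solutions of one of the equations
$$A^{\circ k}(z)=z,\qquad A^{\circ k}(z)=\alpha .$$
Then $|X_k|\gg n^k$, and all but $O(n^{(1-\delta)k})$ points of $X_k$ have degree greater than $n^{\delta k}$ over $\Kab$. Moreover, the equation has $O(n^{(1-\delta)k})$ distinct irreducible factors over $\Kab$. The implied constants depend only on $A$, $K$ and $\alpha$.
\end{theorem}

Notice that the same statements follow over $K$, and that $n^{\delta}\geq e^{1/252}$ for all $n$. In particular, for large $k$ both equations have an irreducible factor of degree greater than $e^{k/252}$. For the second equation with non-periodic $\alpha$, Jones and Levy \cite{jl} conjecture that the number of factors over $K$ is bounded; Theorem \ref{t3} is weaker than this conjecture. A power saving for the related equation $A^{\circ k}(z)=A^{\circ k}(\alpha)$, where $A$ is a polynomial and $\alpha$ is not preperiodic, was obtained by Boxall, Jones and Schmidt \cite{bjs}.

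Our geometric tool is the counting idea from the paper of Pakovich \cite{pak} on symmetries of iterates. By the Riemann--Hurwitz formula, the total ramification of $A^{\circ k}$ is less than twice its degree, however large $k$ is. It is shown in \cite[Section 4]{pak} that, for this reason, a M\"obius symmetry of a long iterate is constrained by the critical values of the second iterate. We apply this count in characteristic $p$, to multivalued differentials in place of M\"obius transformations. It shows that a differential transported along a long iterate is constrained by one fiber of the eleventh iterate, and that this fiber forces the complexity of the differential to grow exponentially.

The differentials arise as follows. We pair a point $x$ with a Galois conjugate $y$ which, on average, is $p$-adically close to $x^p$ or to $x$. The congruences used for this go back to Amoroso and Dvornicich \cite{ad} and to Amoroso and Zannier \cite{az}. A determinant argument in the spirit of \cite{lau}, \cite{hb}, with the dynamical bases of \cite{bak}, puts all the pairs of small height on a curve of degree $D^{O(1)}$. If there were too many pairs, then some component of this curve would stay inside the curve for many iterations and would have a branch reducing to $y=x^p$ or $y=x$. Such a branch defines a differential modulo $p$. The passage from small points to curves in $\P^1\times\P^1$ is also used in \cite{fp}, together with equidistribution and the classification of periodic curves; we need neither of these. Invariant differentials modulo $p$ of rational functions were studied earlier by Buium \cite{bui}.

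In the second section, we show that the eleventh iterate of a non-special function has a fiber of the required kind. In the third section, we prove the growth estimate for differentials. The fourth section contains the determinant argument. In the fifth section, we construct the pairs of conjugate points and relate curves to differentials. In the sixth section, we prove the three theorems stated above.

\section{Functions with a mixed fiber}
For a rational function $F$, we denote by $\crit(F)$ the set of its critical points. We write $A^{-k}(S)$ for the preimage of a set $S$ under $A^{\circ k}$. The first inequality of the next lemma is the one used in \cite[Theorem 4.1]{pak}.

\begin{lemma}\label{rh}
Let $F$ be a separable rational function of degree $d$ over an algebraically closed field, and $T$ a finite subset of $\P^1$. Then
$$|F^{-1}(T)|\geq (|T|-2)d+2,\qquad \sum_{b\in T\cup\crit(F)}\mult_bF\leq |T|+4d .$$
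\end{lemma}
\begin{proof}
By the Riemann--Hurwitz formula, $\sum_b(\mult_bF-1)\leq 2d-2$. The first inequality follows since the multiplicities of the points of $F^{-1}(T)$ add up to $|T|d$. The second follows since $\mult_bF\leq 2(\mult_bF-1)$ for $b\in\crit(F)$, while $\mult_bF=1$ for other $b$.
\end{proof}

We say that a rational function $A$ over an algebraically closed field {\it has a mixed fiber} if there exist a point $t$ and integers $e\neq e'$ such that $A^{-11}\{t\}$ contains at least ten points where $A^{\circ 11}$ has multiplicity $e$, and at least ten points where it has multiplicity $e'$.

In the rest of this section, $A\in\C(z)$ has degree $n\geq 2$, and $\mathcal P$ is the union of the forward orbits of its critical values. If $b\notin\mathcal P$, then $A^{-k}\{b\}$ consists of $n^k$ points of multiplicity one, none of which lies in $\mathcal P$. The set $\mathcal P$ is a union of at most $2n-2$ forward orbits, and $A$ is injective on each of them after the removal of at most one point. Hence, for such an orbit $O$ and a finite set $S$, we have $|A^{-1}(S)\cap O|\leq |S\cap O|+1$. By induction,
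\begin{equation}\label{post}
|A^{-k}(S)\cap\mathcal P|\leq (2n-2)(|S|+k).
\end{equation}

\begin{lemma}\label{six}
If $t$ is not exceptional, then $A^{-6}\{t\}$ is not contained in $\mathcal P$.
\end{lemma}
\begin{proof}
The union $\{t\}\cup A^{-1}\{t\}\cup A^{-2}\{t\}$ contains a set $S$ of three points, for otherwise it would be the whole backward orbit of $t$. By Lemma \ref{rh},
$$|A^{-4}(S)|\geq n^4+2>7(2n-2).$$
Thus, by \eqref{post}, some point of $A^{-4}(S)$ lies outside $\mathcal P$. This point is an iterated preimage of $t$ of order at most six, and its own preimages also lie outside $\mathcal P$.
\end{proof}

We use the following description of special functions (see \cite[Theorem 4.1]{mil}). A function $A$ is special if and only if there exists a function $\nu$ with positive integer values, defined on the set of non-exceptional points and equal to one outside a finite set, such that
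\begin{equation}\label{nu}
\nu(A(a))=\mult_aA\cdot\nu(a).
\end{equation}

\begin{theorem}\label{mixed}
Every non-special rational function $A\in\C(z)$ of degree $n\geq 2$ has a mixed fiber.
\end{theorem}
\begin{proof}
Suppose that $A$ has no mixed fiber. Let $t$ be a non-exceptional point, and let $b\in A^{-i}\{t\}\setminus\mathcal P$, where $i$ is $6$ or $7$. The point $b$ has $n^{11-i}\geq 16$ preimages under $A^{\circ(11-i)}$, and at each of them the multiplicity of $A^{\circ 11}$ equals $\mult_bA^{\circ i}$. Therefore, this number depends only on $t$, and not on $b$ or $i$. We denote it by $\nu(t)$; it is defined by Lemma \ref{six}. Choosing $b\in A^{-6}\{a\}\setminus\mathcal P$ and using the chain rule, we obtain \eqref{nu}. It is also clear that $\nu=1$ outside $\mathcal P$.

Suppose that $\nu\geq 2$ on a set $S$ of five non-exceptional points. The preimages of these points are non-exceptional, and \eqref{nu} shows that $\mult_bA^{\circ k}\geq 2$ for every $b\in A^{-k}(S)\setminus\mathcal P$. Hence, by Lemma \ref{rh} and \eqref{post},
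$$3n^k+2\leq |A^{-k}(S)|\leq \tfrac52 n^k+(2n-2)(5+k),$$
which is false for large $k$. Thus $\nu=1$ outside a set of at most four points, and $A$ is special.
\end{proof}

\begin{example}
For $A=z^2+1$ we have $\mathcal P=\{1,2,5,26,\dots\}\cup\{\infty\}$. Furthermore, $A^{-1}\{2\}=\{1,-1\}$, and the only preimage of $1$ is the critical point $0$. Since $0$ and $-1$ lie outside $\mathcal P$, the fiber $A^{-11}\{2\}$ consists of $2^9$ double points and $2^{10}$ simple points, and so it is mixed.
\end{example}

\section{Differentials in characteristic $p$}
Let $\F$ be an algebraically closed field of characteristic $p>n$, and $B\in\F(z)$ a rational function of degree $n\geq 2$. The multiplicities of iterates of $B$ are products of integers not exceeding $n$. Hence they are prime to $p$, and all the iterates are separable.

Let $g\geq 1$ be an integer, and $u\neq 0$ an element algebraic over $\F(z)$. We set
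$$z_j=B^{\circ j}(z),\qquad u_j=\big((B^{\circ j})'(z)\big)^g\,u,\qquad j\geq 0.$$
The meaning of this definition is that the differential $(dz_j)^g/u_j$ does not depend on $j$.

\begin{theorem}\label{chain}
Suppose that $B$ has a mixed fiber. Let $\Psi\in\F[X,U]$ be a non-zero polynomial of degree at most $H$ in each variable such that $\Psi(z_j,u_j)=0$ for $0\leq j\leq s$. Then
$$n^s\leq 3n^{11}H^{1+28\log n}.$$
\end{theorem}
\begin{proof}
Let us write $\Psi=\sum_i\psi_i(X)U^i$, and let $T$ consist of $\infty$ and of the zeros of the first and the last non-zero $\psi_i$. Then $|T|\leq 2H+1$. We will use $\Psi$ only through two facts: $u$ has no zeros or poles above the points outside $T$, and $u_j$ has degree at most $H$ over $\F(z_j)$ for $j\leq s$. Both facts are preserved if we replace $u$ and $g$ by $u^p$ and $pg$. Thus we may assume that $u$ is separable over $\F(z)$. Set
$$E_j=\F(z_j,u_j),\qquad m_j=[E_j:\F(z_j)].$$
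The extensions $E_j/\F(z_j)$ are separable, and $m_j\leq H$ for $j\leq s$. For $i\leq j$ we have $E_j\subseteq E_i$ and $E_i=\F(z_i)E_j$.

Let $c$ be a place of $E_j$ lying above a point $t$ of the $z_j$-line. We define the {\it weight} $r_j(c)$ of $c$ as its ramification index over $\F(z_j)$, so that the places above $t$ have total weight $m_j$. We define the {\it exponent} of $c$ by
$$\mu_j(c)=1+\ord_t(dz_j)-\frac{\ord_c(u_j)}{g\,r_j(c)},$$
where $\ord_t(dz_j)$ is $0$ for finite $t$ and $-2$ for $t=\infty$. We call $c$ {\it regular} if $\mu_j(c)=1$, and {\it singular} otherwise. All places of $E_0$ above the points outside $T$ are regular.

Now let $i\leq j$, let $c$ be a place of $E_i$ above a point $a$, and let $c'$ be its restriction to $E_j$. Then $c'$ lies above $t=B^{\circ(j-i)}(a)$. Set $e=\mult_aB^{\circ(j-i)}$ and $\varphi=dz_j/dz_i$, so that $u_j=\varphi^gu_i$. Since $e$ is prime to $p$, we have
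$$1+\ord_a(dz_i)+\ord_a\varphi=e\big(1+\ord_t(dz_j)\big).$$
Moreover, if $e(c/c')$ denotes the ramification index of $c$ over $E_j$, then
\begin{equation}\label{tower}
e(c/c')\,r_j(c')=e\,r_i(c).
\end{equation}
These two equalities imply that
\begin{equation}\label{mu}
\mu_i(c)=e\,\mu_j(c').
\end{equation}
We also claim that, for fixed $a$ and $c'$,
\begin{equation}\label{weights}
\sum_{c\mid a,\ c\mid c'}r_i(c)\leq r_j(c').
\end{equation}
Indeed, let us extend the valuation $\ord_a$ of $\F(z_i)$ to an algebraic closure. A place $c$ above $a$ is induced by exactly $r_i(c)$ embeddings of $E_i$ over $\F(z_i)$ into this closure. Likewise, $c'$ is induced by exactly $r_j(c')$ embeddings of $E_j$ over $\F(z_j)$. Since $E_i=\F(z_i)E_j$, distinct embeddings of $E_i$ have distinct restrictions to $E_j$, and \eqref{weights} follows.

Let $j_1$ be the least integer with $n^{j_1}\geq 2H+1$. We show first that {\it for $j\geq j_1$ the singular places of $E_j$ have total weight at most $5m_j$}. Let $\mathcal S$ be a finite set of singular places of $E_j$. By \eqref{mu}, any place of $E_0$ above a place of $\mathcal S$ lies above a point of $T\cup\crit(B^{\circ j})$. Summing \eqref{tower} over all such places of $E_0$ and applying Lemma \ref{rh}, we obtain
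$$[E_0:E_j]\sum_{c'\in\mathcal S}r_j(c')\leq m_0\sum_{b\in T\cup\crit(B^{\circ j})}\mult_bB^{\circ j}\leq m_0(|T|+4n^j)\leq 5m_0n^j .$$
Since $[E_0:E_j]=m_0n^j/m_j$, this proves the claim.

Next we show that
\begin{equation}\label{growth}
m_{j+11}\geq \tfrac32\,m_j,\qquad j\geq j_1.
\end{equation}
Let $t,e,e'$ be as in the definition of a mixed fiber. We can form ten disjoint pairs $(a,a')$ of points of $B^{-11}\{t\}$, with multiplicities $e$ and $e'$ respectively. By the claim just proved, for one of these pairs the singular places of $E_j$ above $a$ and $a'$ have total weight at most $m_j/2$. Hence the regular places above $a$ and $a'$ have total weight at least $3m_j/2$. By \eqref{mu}, a regular place above $a$ restricts to a place of $E_{j+11}$ above $t$ with exponent $1/e$, and a regular place above $a'$ restricts to a place with exponent $1/e'$. Since $e\neq e'$, these two sets of restrictions are disjoint. By \eqref{weights}, their total weight is at least $3m_j/2$, which gives \eqref{growth}.

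To finish the proof, observe that $n^{j_1}\leq 3nH$, so we may assume that $s\geq j_1$. Let $i$ be the integer part of $(s-j_1)/11$. By \eqref{growth}, $(3/2)^i\leq m_{j_1+11i}\leq H$. As $11/\log(3/2)<28$, we conclude that $s\leq j_1+10+28\log H$, and the theorem follows.
\end{proof}

\section{Points of small height near a divisor}
In this section and the next one, $A\in K(z)$ is a non-special rational function of degree $n\geq 2$. We use homogeneous coordinates $(x_0:x_1)$ with $z=x_1/x_0$, and we fix a lift $F=(F_0,F_1)$ of $A$ by coprime forms of degree $n$ over $K$.

By Theorem \ref{mixed}, $A$ has a mixed fiber. The corresponding point $t$ is a critical value of $A^{\circ 11}$, and therefore it is algebraic. Since infinitely many primes split completely in $K$, we can fix a prime $p>n$ and an embedding $\Kb\subset\Qp$ with the following properties:
\begin{itemize}
\item[i)] $K\subset\Q_p$;
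\item[ii)] the coefficients of $F$ lie in $\Z_p$, and the resultant of $F_0$ and $F_1$ is a unit;
\item[iii)] distinct points of $A^{-11}\{t\}$ have distinct reductions.
\end{itemize}
The reduction $B\in\F_p(z)$ of $A$ has degree $n$. By ii), the reduction of a fiber of $A^{\circ 11}$, counted with multiplicities, is a fiber of $B^{\circ 11}$. Hence, by iii), $B$ has a mixed fiber over $\overline{\F}_p$. From now on, constants depend only on $A$, $K$ and the choices just made.

We denote by $v$ the valuation of $\Qp$ with $v(p)=1$. A polynomial, or a pair of homogeneous coordinates, is called {\it primitive} if the minimum of the valuations of its coefficients is zero. Let $r$ be $1$ or $2$. By a {\it form} on $(\P^1)^r$ we mean a polynomial that is homogeneous in each of the $r$ pairs of variables, and by its {\it degree} we mean the largest of the corresponding $r$ degrees. For a primitive form $Q$ over $K$ and a point $P\in(\P^1)^r(\Kb)$, we set
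$$\ell_Q(P)=\min\{1,v(Q(P))\},$$
where $Q$ is evaluated at primitive coordinates. We denote by $\lambda_Q(P)$ the mean value of $\ell_Q$ on the conjugates of $P$ over $K$, and by $\h(P)$ the sum of the canonical heights of the coordinates of $P$.

Let us recall the local decomposition of $\h$ (see \cite[Section 5.9]{sil}). For a place $w$ of a finite extension $E$ of $K$, and for $x\in E^2\setminus\{0\}$, set
$$G_w(x)=\lim_{k\to\infty}n^{-k}\log\|F^{\circ k}(x)\|_w,$$
where $\|\cdot\|_w$ is the maximum norm. Then $G_w(F(x))=nG_w(x)$, and
$$\h(x)=\sum_w\frac{[E_w:\Q_w]}{[E:\Q]}\,G_w(x),\qquad \big|G_w(x)-\log\|x\|_w\big|\leq c_w .$$
Here $c_w$ depends only on the place of $K$ below $w$. It vanishes for all but finitely many places of $K$, and in particular for the place defined by $v$.

The next lemma is a version of a construction from \cite{bak}.

\begin{lemma}\label{basis}
Let $L=n^k$, where $k\geq 1$. The $L$ forms
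$$f=\prod_{i=0}^{k-1}(F^{\circ i})_0^{\,a_i}\,(F^{\circ i})_1^{\,n-1-a_i},\qquad 0\leq a_i\leq n-1,$$
are a basis of the $\Z_p$-module of binary forms of degree $L-1$. Each of them satisfies
$$\log|f(x)|_w\leq (L-1)G_w(x)+k(n-1)c_w .$$
\end{lemma}
\begin{proof}
The estimate follows from $\log\|F^{\circ i}(x)\|_w\leq n^iG_w(x)+c_w$. It is enough to prove the first statement modulo $p$. We use induction on $k$, the case $k=1$ being clear. Set $m=n^{k-1}-1$. By the induction hypothesis, our forms span the space of all sums
$$\sum_{a=0}^mM_aF_0^aF_1^{m-a},$$
where the $M_a$ are forms of degree $n-1$. If such a sum vanishes and $a$ is the largest index with $M_a\neq 0$, then $F_1$ divides $M_aF_0^a$. This is impossible, since $F_0$ and $F_1$ are coprime modulo $p$ and $\deg M_a<n$. Thus the span has dimension $n(m+1)=L$.
\end{proof}

\begin{theorem}\label{det}
There exists a constant $C_0\geq 1$ with the following property. Let $r\in\{1,2\}$, $b\geq 1$ and $0<\lambda\leq 1$, and let $Q$ be a primitive form on $(\P^1)^r$ over $K$ of degree at most $b$. Then the set $\Sigma$ of points $P\in(\P^1)^r(\Kb)$ such that
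$$\h(P)\leq\frac{\lambda^2}{C_0b},\qquad \lambda_Q(P)\geq\lambda$$
is contained in the zero set of a non-zero form over $K$ of degree at most $C_0(b/\lambda^2)^2$.
\end{theorem}
\begin{proof}
Set $\gamma=(\log p)/[K:\Q]$ and require that $C_0\geq 8/\gamma$. Let $L=n^k$ with $k\geq 1$, and let $N=L^r$. We denote by $V$ the $\Z_p$-module of forms of degree $L-1$ in each pair of variables. It has a basis $f_1,\dots,f_N$ consisting of products of the forms from Lemma \ref{basis}.

Suppose that no non-zero form over $K$ of these degrees vanishes on $\Sigma$. Since $\Sigma$ is Galois stable, the same is true over $\Kb$. Hence there exist $P_1,\dots,P_N\in\Sigma$ such that
$$\Delta=\det\big(f_i(P_j)\big)\neq 0 .$$
Here we fix coordinates of the points $P_j$ in a finite Galois extension $E$ of $K$. We write $G_w(P_j)$ for the sum of the values of $G_w$ on the $r$ pairs of coordinates.

By Lemma \ref{basis}, for every place $w$ of $E$,
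$$\log|\Delta|_w\leq (L-1)\sum_jG_w(P_j)+Nrk(n-1)c_w+\epsilon_wN\log N,$$
where $\epsilon_w=1$ for archimedean $w$ and $\epsilon_w=0$ otherwise. For $\sigma\in\Gal(E/K)$, let $\Delta_\sigma$ be the determinant formed in the same way from primitive coordinates of the points $\sigma P_j$. If $w$ is the place given by the valuation $v\circ\sigma$, then
$$\log|\Delta|_w=(L-1)\sum_jG_w(P_j)-v(\Delta_\sigma)\log p .$$
Therefore, the product formula yields
\begin{equation}\label{upper}
\frac{\gamma}{[E:K]}\sum_\sigma v(\Delta_\sigma)\leq L\sum_j\h(P_j)+C_1N\log L\leq N\Big(\frac{\gamma\lambda^2L}{8b}+C_1\log L\Big)
\end{equation}
for some constant $C_1$.

Let us estimate $v(\Delta_\sigma)$ from below. Let $V_i\subseteq V$ be the submodule of forms divisible by $Q^i$. Since $Q$ is primitive, $V/V_i$ is free by the Gauss lemma. Its rank is at most
$$L^r-\max\{L-ib,0\}^r\leq i\beta,\qquad\text{where }\ \beta=2bN/L .$$
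Hence $V$ has a basis $e_1,\dots,e_N$ such that $e_m$ is divisible by $Q^{\lfloor (m-1)/\beta\rfloor}$. Passing to this basis does not change $v(\Delta_\sigma)$. After this change, every term in the expansion of $\Delta_\sigma$ has valuation at least
$$\sum_{m=1}^N\ell_m\Big(\frac{m-1}{\beta}-1\Big),$$
where $\ell_1,\dots,\ell_N\in[0,1]$ are the numbers $\ell_Q(\sigma P_j)$ in some order. Let $S_\sigma\leq N$ be the sum of these numbers. Since
$$\sum_m(m-1)\ell_m\geq\sum_{i<m}\ell_i\ell_m\geq\frac{S_\sigma^2-S_\sigma}{2}$$
and $\beta\geq 1$, we obtain $v(\Delta_\sigma)\geq S_\sigma^2/(2\beta)-2N$. The mean value of $S_\sigma$ is at least $\lambda N$. Thus, by convexity,
\begin{equation}\label{lower}
\frac{1}{[E:K]}\sum_\sigma v(\Delta_\sigma)\geq\frac{\lambda^2N^2}{2\beta}-2N=N\Big(\frac{\lambda^2L}{4b}-2\Big).
\end{equation}

It follows from \eqref{upper} and \eqref{lower} that
$$\lambda^2L/b\leq C_2\log L\leq C_2\sqrt L$$
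for some constant $C_2\geq 1$, that is, $L\leq C_2^2(b/\lambda^2)^2$. Therefore, our supposition is false if $L$ is the least power of $n$ exceeding $C_2^2(b/\lambda^2)^2$. This proves the theorem with $C_0=\max\{8/\gamma,\,nC_2^2\}$.
\end{proof}

\section{Pairs of conjugate points and curves}
Let $\Phi=(A,A)$ be the product map of $\P^1\times\P^1$. For $q\in\{1,p\}$, we set
$$x^{(q)}=(x_0^q,x_1^q),\qquad \Gamma_q(x,y)=x_0^qy_1-x_1^qy_0,$$
and we write $\ell_q$ and $\lambda_q$ for the functions $\ell_Q$ and $\lambda_Q$ with $Q=\Gamma_q$. These functions measure how close a point is to the diagonal, or to the curve $y=x^p$.

\begin{lemma}\label{partner}
Let $x\in\P^1(\Kb)$ satisfy $[\Kab(x):\Kab]\leq D$. Then there exist $q\in\{1,p\}$ and a conjugate $y$ of $x$ over $K$ such that
$$\lambda_q(x,y)\geq\frac{1}{(p-1)D},$$
and such that $y\neq x$ in the case $q=1$.
\end{lemma}
\begin{proof}
Let $f$ be the irreducible binary form over $\Kab$ that vanishes at $x$, scaled so that one of its coefficients equals $1$. Its degree $d$ is at most $D$, and its coefficients generate a finite abelian extension $M$ of $K$. Since $K\subset\Q_p$, the local Kronecker--Weber theorem gives $M\subset\Q_p(\zeta_m)$, where $\zeta_m$ is a root of unity of order $m$. We take $m$ minimal. The ring of integers of $\Q_p(\zeta_m)$ is $\Z_p[\zeta_m]$.

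If $p\nmid m$, we set $q=p$ and let $\tau$ be the Frobenius automorphism of $\Q_p(\zeta_m)$. If $p\mid m$, we set $q=1$ and let $\tau$ be an automorphism of $\Q_p(\zeta_m)$ over $\Q_p(\zeta_m^p)$ that is non-trivial on $M$. It exists by the minimality of $m$, and it multiplies $\zeta_m$ by a $p$-th root of unity. In both cases,
\begin{equation}\label{cong}
v\big(\tau(a)-a^q\big)\geq\frac{1}{p-1},\qquad a\in\Z_p[\zeta_m].
\end{equation}
The roots $y_1,\dots,y_d$ of $\tau f$ are conjugates of $x$ over $K$. If $q=1$, then $f$ and $\tau f$ are non-proportional irreducible forms over $\Kab$, and so none of the $y_i$ equals $x$.

Let $\sigma\in\Gal(\Kb/K)$, and let $f_\sigma$ be a primitive form over $M$ proportional to $\sigma f$. We take primitive coordinates of $\sigma x$. Since $f_\sigma(\sigma x)=0$, it follows from \eqref{cong} that the value of $\tau f_\sigma$ at $(\sigma x)^{(q)}$ has valuation at least $1/(p-1)$. On the other hand, $\sigma$ and $\tau$ commute on $M$, so the roots of the primitive form $\tau f_\sigma$ are $\sigma y_1,\dots,\sigma y_d$. By the Gauss lemma, the above value equals $\prod_i\Gamma_q(\sigma x,\sigma y_i)$ up to a unit. Hence
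$$\sum_{i=1}^d\ell_q(\sigma x,\sigma y_i)\geq\frac{1}{p-1}.$$
Averaging over $\sigma$, we see that one of the points $y_i$ has the required property.
\end{proof}

\begin{lemma}\label{mono}
Let $q\in\{1,p\}$ and $x,y\in\P^1(\Kb)$. Then the following statements hold.
\begin{itemize}
\item[i)] We have $\lambda_q(\Phi(x,y))\geq\lambda_q(x,y)$.
\item[ii)] Let $R$ be a primitive form over $K$ vanishing at $(x,y)$, and suppose that the binary form $Q$ obtained from $R$ by the substitution $y=x^{(q)}$ is primitive. Then $\lambda_Q(x)\geq\lambda_q(x,y)$.
\end{itemize}
\end{lemma}
\begin{proof}
Since $\Phi$ and $R$ are defined over $K$, it is enough to prove the inequalities with $\ell$ in place of $\lambda$. We may assume that $\ell_q(x,y)>0$. Let $I$ be the ideal of elements of valuation at least $\ell_q(x,y)$; it contains $p$. In primitive coordinates, $y\equiv\theta x^{(q)}$ modulo $I$ for some unit $\theta$, which gives ii). Further, $F(x)$ and $F(y)$ are primitive, and since the coefficients of $F$ lie in $\Z_p$,
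$$F(y)\equiv\theta^nF(x^{(q)})\equiv\theta^nF(x)^{(q)}\pmod I .$$
This gives i).
\end{proof}

Let $\mathcal Y\subset\P^1\times\P^1$ be an irreducible curve over $\Kb$, and $R_{\mathcal Y}$ a primitive form defining it. We say that $\mathcal Y$ is {\it $q$-degenerate} if the reduction of $R_{\mathcal Y}(x,x^{(q)})$ vanishes identically and, in the case $q=1$, the curve $\mathcal Y$ is not the diagonal.

\begin{theorem}\label{curve}
Let $\mathcal C\subset\P^1\times\P^1$ be the zero set of a non-zero form over $K$ of degree at most $L$. Suppose that a $q$-degenerate curve $\mathcal Y$ satisfies $\Phi^{\circ j}(\mathcal Y)\subseteq\mathcal C$ for $0\leq j\leq s$. Then
$$n^s\leq 3n^{11}(2L^2)^{1+28\log n}.$$
\end{theorem}
\begin{proof}
We use affine coordinates. Let $\xi$ be a variable, and $\Omega$ an algebraic closure of $\Qp(\xi)$. We extend $v$ to $\Qp(\xi)$ as the Gauss valuation, and then further to $\Omega$. The value group is still $\Q$, and the residue $z$ of $\xi$ is transcendental over $\overline{\F}_p$.

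The polynomial $R_{\mathcal Y}(\xi,Y)$ is primitive, and its reduction vanishes at $z^q$. Factoring it into primitive factors of degree one, we find a root $\eta\in\Omega$ with residue $z^q$. Set
$$\xi_j=A^{\circ j}(\xi),\qquad \eta_j=A^{\circ j}(\eta),\qquad z_j=B^{\circ j}(z).$$
Since $B$ is defined over $\F_p$, the residues of $\xi_j$ and $\eta_j$ are $z_j$ and $z_j^q$. In particular, $\xi_j$ and $\eta_j$ are transcendental over $\Qp$, and the denominator $F_0(1,\cdot)$ of $A$ is a unit at both of them. Notice also that $B'(z_j)\neq 0$, because $B$ is separable. Let $R(X,Y)$ be a squarefree equation of the affine part of $\mathcal C$. Then $R(\xi_j,\eta_j)=0$ for $0\leq j\leq s$.

We now construct an integer $g\geq 1$, non-zero elements $\rho_j\in\Omega$, and a non-zero polynomial $\Psi_0(X,U)$ over $K$ of degree at most $2L^2$ in each variable, such that $\rho_{j+1}/\rho_j$ is a unit with residue $B'(z_j)^g$, and $\Psi_0(\xi_j,\rho_j)=0$ for $0\leq j\leq s$.

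If $q=1$, we set
$$g=1,\qquad \rho_j=\eta_j-\xi_j,\qquad \Psi_0=R(X,X+U).$$
Since $\mathcal Y$ is not the diagonal, $\rho_0\neq 0$. If $\rho_j\neq 0$, then $\rho_{j+1}/\rho_j$ is the difference quotient of $A$ at the points $\xi_j$ and $\eta_j$, which both have residue $z_j$. Hence its residue is $B'(z_j)$, and in particular $\rho_{j+1}\neq 0$.

If $q=p$, we extend the derivation $d/d\xi$ to $\Omega$ and set
$$g=p-1,\qquad \rho_j=\frac{d\eta_j}{d\xi_j},\qquad \Psi_0={\rm Res}_Y(R,\,R_X+UR_Y).$$
Here both polynomials in the resultant are given the formal degree $\deg_YR$, which is positive. The elements $\rho_j$ are non-zero, since $\eta_j$ is transcendental and $\Omega$ has characteristic zero. The quotient $\rho_{j+1}/\rho_j=A'(\eta_j)/A'(\xi_j)$ has residue
$$B'(z_j^p)/B'(z_j)=B'(z_j)^{p-1}.$$
Differentiating the equality $R(\xi_j,\eta_j)=0$, we see that $\Psi_0(\xi_j,\rho_j)=0$. The polynomial $\Psi_0$ is non-zero, because $R$ and $R_Y$ have no common roots as polynomials in $Y$ over $K(X)$. Finally, the Sylvester determinant shows that $\Psi_0$ has degree at most $2L^2$ in $X$ and at most $L$ in $U$.

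In both cases, all the $\rho_j$ have the same valuation. Let us choose $a\in\Qp$ with this valuation. Let $u_j\neq 0$ be the residue of $\rho_j/a$, and let $\Psi\neq 0$ be the reduction of a primitive constant multiple of $\Psi_0(X,aU)$. Then $\Psi(z_j,u_j)=0$ for $0\leq j\leq s$, and
$$u_j=\big((B^{\circ j})'(z)\big)^gu_0$$
by the chain rule. It remains to apply Theorem \ref{chain} with $H=2L^2$.
\end{proof}

\section{Points of bounded degree and irreducible factors}

\begin{proof}[Proof of Theorem \ref{t2}]
We keep the notation of the two previous sections. The implied constants below do not depend on $D$. Set
$$\lambda=\frac{1}{(p-1)D},\qquad \varepsilon_1=\frac{\lambda^2}{C_0p},\qquad L=\big\lfloor C_0(p/\lambda^2)^2\big\rfloor,\qquad \vartheta=1+28\log n,$$
and let $s$ be the least integer with $n^s>3n^{11}(2L^2)^{\vartheta}$. Then
$$\varepsilon_1\gg D^{-2},\qquad L\ll D^4,\qquad n^s\ll D^{8\vartheta}.$$
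Further, set $b=(p+1)L$ and $\varepsilon_2=\lambda^2/(C_0b)$, so that $\varepsilon_2\gg D^{-6}$. We will count the points $x$ with
\begin{equation}\label{small}
[\Kab(x):\Kab]\leq D,\qquad \h(x)\leq\min\big\{\tfrac12\varepsilon_1n^{-s},\,\varepsilon_2\big\}.
\end{equation}
To each of them we attach $q$ and $y$ as in Lemma \ref{partner}. It is enough to count the points with a fixed value of $q$.

By Theorem \ref{det} applied to $\Gamma_q$, all points $P$ of $\P^1\times\P^1$ with $\h(P)\leq\varepsilon_1$ and $\lambda_q(P)\geq\lambda$ lie on a curve $\mathcal C$ defined by a form over $K$ of degree at most $L$. Since $\h(y)=\h(x)$, it follows from \eqref{small} and Lemma \ref{mono}, i) that our pairs satisfy
\begin{equation}\label{stay}
\Phi^{\circ j}(x,y)\in\mathcal C,\qquad 0\leq j\leq s .
\end{equation}
Let us call an irreducible component $\mathcal Y$ of $\mathcal C$ over $\Kb$ {\it persistent} if $\Phi^{\circ j}(\mathcal Y)\subseteq\mathcal C$ for $0\leq j\leq s$.

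Suppose that $\mathcal Y$ is not persistent and has bidegree $(d_1,d_2)$. Then for some $j\leq s$ it is not contained in the curve $(\Phi^{\circ j})^{-1}(\mathcal C)$, which is defined by a form of degree at most $Ln^s$. By the B\'ezout theorem, $\mathcal Y$ contains at most $(d_1+d_2)Ln^s$ points satisfying \eqref{stay}. Therefore, the non-persistent components together contain at most
$$2L^2n^s\ll D^{8+8\vartheta}$$
of our pairs.

Let $\mathcal W$ be the union of the persistent components, with the diagonal omitted if $q=1$. Since $y\neq x$ for $q=1$, all the remaining pairs lie on $\mathcal W$. We may assume that $\mathcal W$ is non-empty. It is Galois stable, and hence it has a primitive squarefree equation $R$ over $K$ of degree at most $L$. By Theorem \ref{curve} and the choice of $s$, no component of $\mathcal W$ is $q$-degenerate. Up to a unit, $R$ is the product of primitive equations of these components. Thus the binary form $Q$ obtained from $R$ by the substitution $y=x^{(q)}$ is primitive, and its degree is at most $b$. By Lemma \ref{mono}, ii), we have $\lambda_Q(x)\geq\lambda$ for each of our pairs $(x,y)$ on $\mathcal W$. Since $\h(x)\leq\varepsilon_2$, Theorem \ref{det} with $r=1$ shows that the number of such $x$ is at most
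$$C_0(b/\lambda^2)^2\ll D^{12}.$$

We conclude that \eqref{small} has $O(D^{8+8\vartheta})$ solutions, while the bound for the height in \eqref{small} is $\gg D^{-2-8\vartheta}$. Since
$$8+8\vartheta=16+224\log n\leq\kappa,$$
the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
If $A$ is not special, the statement follows from Theorem \ref{t2}, because preperiodic points have height zero and $[\Kab(x):\Kab]\leq[K(x):K]$.

If $A$ is special, then there is a non-constant morphism from $\mathbb G_m$ or from an elliptic curve to $\P^1$, defined over a finite extension of $K$, such that all but at most two preperiodic points of $A$ are images of torsion points (see \cite{mil}). A preperiodic point of degree at most $D$ then comes from a torsion point of degree $O(D)$. Such a torsion point has order $O(D^2)$. For roots of unity this is elementary, and for elliptic curves it follows from the theorem of Masser \cite{mas} that a fixed curve has $O(d\log d)$ torsion points in a field of degree $d\geq 2$. Since there are at most $m^2$ points of order $m$, we obtain $N_A(D)\ll D^6$.
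\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
For the equation $A^{\circ k}(z)=\alpha$, Lemma \ref{six} gives $|X_k|\geq n^{k-6}$ for $k\geq 6$. The equation $A^{\circ k}(z)=z$ has $n^k+1$ solutions counted with multiplicity. Its multiple solutions belong to parabolic cycles. There are finitely many such cycles, and the multiplicity of a parabolic point is bounded independently of $k$ (see \cite[Section 10]{mil2}). Thus $|X_k|=n^k+O(1)$ in this case.

In both cases, $\h(x)\leq n^{-k}\h(\alpha)$ for all $x\in X_k$. Set $D=n^{\delta k}$, so that $D^\kappa=n^{(1-\delta)k}$. For large $k$, all points of $X_k$ satisfy the height condition of Theorem \ref{t2}. Hence at most $Cn^{(1-\delta)k}$ of them have degree at most $D$ over $\Kab$. The other points form at most $(n^k+1)/D$ orbits under $\Gal(\Kb/\Kab)$. Since the distinct irreducible factors over $\Kab$ correspond to the orbits in $X_k$, their number is $O(n^{(1-\delta)k})$.
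\end{proof}

\end{document}
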